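# Moduli spaces of rank two sheaves on projective space are connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonempty Gieseker–Maruyama moduli space of semistable rank two sheaves on $\mathbb P^n$ is connected, and in fact rationally chain connected, in any characteristic. This was open already for $\mathbb P^3$. We also determine the Hilbert polynomials for which the moduli space is nonempty. The proof resembles the method by which Hartshorne, Lella and Schlesinger specialize space curves to extremal curves, using monoid equations and weighted degenerations.

## 1. Introduction

Let $k$ be an algebraically closed field and let $n\ge2$. Let $M(P)$ be the Gieseker–Maruyama moduli scheme of semistable torsion-free sheaves on $\mathbb P^n$ with Hilbert polynomial $P$. In rank one it is connected, by Hartshorne's theorem on Hilbert schemes [Ha].

In rank two on $\mathbb P^3$, the number of irreducible components is unbounded [Ein], and it has been an open problem whether $M(P)$ is always connected. The problem is stated in [GJ, Introduction]; see also [ABJR, §1.1]. The analogous statement is false on the quadric threefold [TV].

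**Previous results.** After a twist we may assume $c_1\in\{0,-1\}$. On $\mathbb P^3_{\mathbb C}$, connectedness was known in the following cases.

- The class $c_3$ is maximal: Okonek–Spindler [OS] and Schmidt [Sch].
- $c_2=2$ and $c_3\ge 0$: Jardim–Markushevich–Tikhomirov [JMT] and Almeida–Jardim–Tikhomirov [AJT].
- $c_1=c_2=0$ and $c_3\ge-20$: Guimarães–Jardim [GJ].
- $c_1=-1$ and $c_3=c_2^2-2$: Almeida–Jardim–Oliveira [AJO].
- $c_1=-1$ and $c_2=1$: Almeida–Bignami–Jardim–Ricolfi [ABJR].

We settle the problem for all Chern classes, in every dimension and every characteristic.

**Theorem A.** *Let $P$ be the Hilbert polynomial of a rank two sheaf on $\mathbb P^n$. Any two closed points of $M(P)$ are joined by a chain of rational curves. In particular, $M(P)$ is connected whenever it is nonempty.*

We join every point to an explicit *extremal sheaf*. This also decides when $M(P)$ is nonempty.

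**Theorem B.** *Assume $c_1\in\{0,-1\}$ and put $p(t)=2\binom{t+n}{n}-P(t)$. Then $M(P)\neq\emptyset$ if and only if either $p=0$, or there are an integer $1\le s\le n-1$ and a nonzero ideal sheaf $\mathcal J$ on $\mathbb P^s$ such that*
$$p(t)=2\binom{t+s}{s}-P_{\mathcal J}(t-1)\qquad\text{or}\qquad p(t)=2\binom{t+s}{s}-\binom{t+s-1}{s}-P_{\mathcal J}(t-1).$$

The possible Hilbert polynomials $P_{\mathcal J}$ are given by Macaulay's theorem [Mac]. For $\mathbb P^3_{\mathbb C}$, Theorem B recovers the list in [AJO, Main Theorem (a)]. We know of no earlier classification for $n\geq4$.

**Method.** Hartshorne, Lella and Schlesinger [HLS] place a space curve on a *monoid*, a surface whose equation is linear in one variable. A weighted degeneration then carries the curve to the extremal curve with ideal
$$(x^2,\ xy,\ y^d,\ xg-y^{d-1}f),\qquad f,g\in k[z,w].\tag{1.1}$$

Our argument has two similar ingredients. First we degenerate a sheaf until it is homogeneous in one variable $x_0$. Then we replace its sections $f$ of lowest order in $x_0$ by sections of monoid type, $f+x_0^j\phi(f)$, and degenerate again. The process terminates. The main point (Proposition 5.2) is that a stable rank two sheaf at which it terminates lies between $\mathcal O(-1)^2$ and $\mathcal O^2$. The general scheme of alternating deformations with degenerations goes back to [Ha]; see also [Pa, PS].

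**Conventions.** Polynomials are compared at large arguments. A torsion-free sheaf of rank one on a projective space has the form $\mathcal I_Z(d)$. In this notation $Z$ always has codimension at least two and may be empty. We write $y\sim y'$ if two points are joined by a chain of rational curves. The members of a flat family of semistable sheaves over an open subset of an affine space are equivalent under $\sim$.

We use the following standard facts; see [HL], and [La] for positive characteristic.

- Stability and semistability are open conditions.
- A semistable sheaf over the fraction field of a discrete valuation ring extends to a flat family with semistable special fibre (Langton's theorem, [HL, 2.B.1]).
- $M(P)$ is projective, and its closed points are S-equivalence classes.
- $M(P)$ embeds $\mathrm{GL}_{n+1}$-equivariantly in the projective space of a representation. Indeed, in its construction as a GIT quotient, $\mathrm{GL}_{n+1}$ acts on the Quot scheme and on its polarization, commuting with the group being divided out.

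## 2. Extremal sheaves

For a linear subspace $\Lambda\subseteq\mathbb P^n$ and a subsheaf $K\subseteq\mathcal O_\Lambda^2$, put
$$E(K)=\ker\big(\mathcal O_{\mathbb P^n}^2\to\mathcal O_\Lambda^2/K\big).$$
A flat family of quotients gives a flat family of sheaves $E(K)$.

We often use the following fact. A rank one subsheaf of $\mathcal O^2$ has $c_1\le0$, and if $c_1=0$ then it lies in $v\mathcal O$ for some $v\in k^2$.

**Lemma 2.1** (compare [GJ, §3]). *Suppose $\dim(\mathcal O_\Lambda^2/K)\le n-2$.*

1. *$E(K)$ is semistable if and only if $P_{\xi(K)}\ge P_K/2$ for every nonzero linear map $\xi:k^2\to k$. It is stable if and only if all these inequalities are strict.*
2. *If $E(K)$ is strictly semistable, it is S-equivalent to $E(\mathcal J\oplus \mathcal J')$ for ideal sheaves $\mathcal J,\mathcal J'$ on $\Lambda$ with the same Hilbert polynomial.*
3. *If $K'\subseteq \mathcal O_\Lambda^2$ and $E(K')\cong E(K)$, then $K'=gK$ for some $g\in \mathrm{GL}_2(k)$.*

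*Proof.* We have $E(K)^{**}=\mathcal O^2$, which gives (3). By the fact above, only the subsheaves $E(K)\cap\ker\xi$ need to be tested for stability. The Hilbert polynomials of $E(K)\cap\ker\xi$ and $\xi(E(K))$ exceed those of $K\cap\ker\xi$ and $\xi(K)$ by the same amount, namely the Hilbert polynomial of the ideal of $\Lambda$. This gives (1). For (2), choose $\xi$ giving equality and take $\mathcal J=K\cap\ker\xi$ and $\mathcal J'=\xi(K)$. ∎

Call an embedding $K\hookrightarrow\mathcal O_\Lambda^2$ *semistable* if $E(K)$ is semistable. Such embeddings form an open subset of the vector space $\operatorname{Hom}(K,\mathcal O_\Lambda^2)$. Therefore
$$\text{all semistable embeddings of a fixed sheaf } K \text{ give equivalent points.}\tag{2.1}$$

**Definition 2.2.** A sheaf is *extremal* if it is $\mathcal O^2$, or if it is $E(K)$ with $\Lambda\cong\mathbb P^s$, $1\le s\le n-1$, and $K$ of one of the following types, where $d\geq1$.

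- **Type I.** $K=\mathcal I_Z(-d)$, embedded by two linearly independent forms $(f_1,f_2)$ of degree $d$.
- **Type II.** $K=\mathcal O_\Lambda(-1)\oplus\mathcal I_Z(-d)$, with a semistable embedding.

Every sheaf of type I is stable. For $s\le n-2$ this follows from Lemma 2.1, since $\xi(K)\cong K$. For $s=n-1$ we have $c_1(E(K))=-1$ and $E(K)\cap v\mathcal O\cong\mathcal O(-1)$ for all $v\ne 0$, so no rank one subsheaf has $c_1\geq 0$.

Type II exists for all $s,d,Z$. Use the embedding
$$\begin{pmatrix}x_0&-x_1^d\\x_1&x_0^d\end{pmatrix}.$$
Then each $\xi(K)$ contains a copy of each summand of $K$, so $P_{\xi(K)}\ge P_K/2$.

## 3. Weighted degeneration

Fix $r\ge1$. Put $R=k[x_1,\dots,x_r]$, $S=R[x_0]$ and $H=\{x_0=0\}\subset\mathbb P^r$. Let $A=\mathbb G_a^r\rtimes\mathbb G_m$ be the group generated by the following automorphisms of $S$, where $1\le i\le r$:
$$\lambda_t:\ x_0\mapsto tx_0,\ \ x_i\mapsto x_i;\qquad\qquad \tau_c:\ x_0\mapsto x_0,\ \ x_i\mapsto x_i+c_ix_0 .$$
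They satisfy $\lambda_t\tau_c\lambda_t^{-1}=\tau_{tc}$. "Weight" always refers to $\lambda$. When $\mathbb P^r$ is a linear subspace of $\mathbb P^n$, we let $A$ act on $\mathbb P^n$ by fixing the linear forms that define $\mathbb P^r$.

Let $Y$ be a closed $A$-stable subset of the projective space of a representation of $A$. Call $y\in Y$ *terminal* if it is fixed by $\lambda$ and no other point $z\in Y$ satisfies $\lim_{t\to0}\lambda_tz=y$.

**Lemma 3.1.** *Every point of $Y$ is equivalent in $Y$ to a terminal point. Terminal points are fixed by $A$.*

*Proof.* A $\lambda$-fixed point is an eigenline, so it has a weight. If $z$ is not fixed, its orbit closure is a rational curve. Its limit at $t=\infty$ has strictly larger weight than its limit at $t=0$. So every point is equivalent to a fixed point, and every nonterminal fixed point is equivalent to one of larger weight. There are only finitely many weights.

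If $y$ is terminal, then $\lambda_t\tau_cy=\tau_{tc}y\to y$ as $t\to0$. Hence $\tau_cy=y$. ∎

**Lemma 3.2.** *A stable sheaf $E$ whose moduli point is fixed by $A$ admits an $A$-equivariant structure.*

*Proof.* Since $E$ is simple, the pairs $(g,\ gE\xrightarrow{\sim}E)$ form a central extension of $A$ by $\mathbb G_m$. This is a smooth connected solvable linear group. It is therefore the semidirect product of its unipotent radical and the two-dimensional torus lying over $\lambda(\mathbb G_m)$. The radical maps isomorphically onto $\mathbb G_a^r$, and the extension of tori splits. Hence the whole extension splits. ∎

Let $\partial^\alpha$ be the Hasse derivatives on $R$, defined by $f(x+c)=\sum_\alpha c^\alpha\partial^\alpha f(x)$. For a graded vector space $V$, they act coefficientwise on $F=V\otimes R$. A graded submodule $N\subseteq F$ is *saturated* if no nonzero element of $F/N$ is killed by $(x_1,\dots,x_r)$. In that case a general linear form is a nonzerodivisor on $F/N$.

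**Lemma 3.3.** *Let $E\neq0$ be an $A$-equivariant torsion-free sheaf on $\mathbb P^r$, and let $\Gamma=\bigoplus_dH^0(E(d))$. There is a graded vector space $V$ of dimension $\operatorname{rk}E$, with trivial $A$-action, such that*
$$\Gamma=\bigoplus_{i\in\mathbb Z}x_0^iN_i\ \subseteq\ F[x_0^{\pm1}],\qquad F=V\otimes R .$$
*The $N_i\subseteq F$ are saturated graded submodules, zero for $i\ll0$ and equal to $F$ for $i\gg0$. They satisfy*
$$N_i\subseteq N_{i+1},\qquad \partial^\alpha N_i\subseteq N_{i+|\alpha|}.\tag{3.1}$$

*Proof.* The translations act simply transitively on $\mathbb P^r\setminus H$. So on this open set $E$ is free, with a basis of translation-invariant sections. Choose this basis to consist of weight vectors, and multiply each by the power of $x_0$ that makes its weight zero. Let $V$ be the span of the resulting elements. Then $\Gamma\subseteq\Gamma[x_0^{-1}]=F[x_0^{\pm1}]$, and the displayed decomposition is the weight decomposition.

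Finite generation of $\Gamma$ gives $N_i=0$ for $i\ll0$. Also $x_0^iV\subseteq\Gamma$ for $i\gg0$. The inclusions (3.1) express that $\Gamma$ is stable under multiplication by $x_0$ and under the $\tau_c$.

Finally, suppose $(x_1,\dots,x_r)f\subseteq N_i$. Then a power of every variable multiplies $x_0^if$ into $\Gamma$, so $x_0^if\in\Gamma$. Thus $N_i$ is saturated. ∎

If $A$ acts trivially on $k^e$ and $E\subseteq k^e\otimes\mathcal O$ is invariant of rank $e$, then $V=k^e$, placed in degree zero.

**Notation.** Let $a$ be the least index with $N_a\ne0$. Let $V'$ be the smallest subspace of $V$ with $N_a\subseteq V'\otimes R$. It is a graded subspace.

## 4. Deformations of monoid type

Keep the notation of Lemma 3.3. For $j\ge1$ put $b=a+j$ and
$$\mathcal H_j=\operatorname{Hom}_H\big(\widetilde{N_a},\ (N_{b+1}/N_b)^\sim(-j)\big).$$
For $\phi\in\mathcal H_j$ define, in large degrees,
$$\Gamma_\phi=\Big\{\sum_ix_0^if_i\ :\ f_i\in N_i\text{ for }i\ne b,\quad f_b\in N_{b+1},\quad f_b\equiv\phi(f_a)\bmod N_b\Big\}.$$
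This is an $S$-submodule of $F[x_0^{\pm1}]$ with the same Hilbert polynomial as $\Gamma$. As a submodule, it determines $\phi$. Let $E_\phi$ be the associated sheaf. The sheaves $E_{t\phi}$ form a flat family over $\mathbb A^1$, with
$$E_0=E,\qquad \lambda_t\Gamma_\phi=\Gamma_{t^j\phi}.\tag{4.1}$$
Thus $E_\phi$ degenerates to $E$ under $\lambda_t$ as $t\to0$. In particular, $E_\phi$ is stable if $E$ is.

Call $\phi$ *small* if its image is a torsion sheaf on $H$. Then $E_\phi$ and $E$ agree outside codimension two, so $E_\phi\subseteq E^{**}$.

For example, the ideal (1.1) is obtained by this formula from $N_0=(y^d,y^{d-1}f)$, $N_1=(y)$ and $N_2=R$, with $\phi(y^d)=0$ and $\phi(y^{d-1}f)=-g$. In [HLS] the monoid is found by a dimension count. We obtain ours by differentiation.

**Lemma 4.1.** *Let $N,N'\subseteq F$ be graded submodules with $N'$ saturated. Let $U\subseteq V$ be the smallest subspace with $N\subseteq U\otimes R$, and assume $U\not\subseteq N'$. Let $e\ge0$ be such that $\partial^\alpha N\subseteq N'$ whenever $|\alpha|<e$. Then for every $d\ge-e$ there is a nonzero map $\widetilde N\to(F/N')^\sim(d)$ with values in the image of $U\otimes R$.*

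*In particular, if $\mathcal J$ is a nonzero ideal sheaf on a projective space and $W$ is a nonempty closed subscheme, then*
$$\operatorname{Hom}(\mathcal J,\mathcal O_W(d))\ne0\quad\text{for all }d\ge0.\tag{4.2}$$

*Proof.* The space $U$ is spanned by the values $f(c)=\sum_\alpha(c-x)^\alpha\partial^\alpha f$, for $f\in N$ and $c\in k^r$. So $\partial^\alpha N\not\subseteq N'$ for some $\alpha$. Choose such an $\alpha$ with $|\alpha|$ minimal. Then $|\alpha|\ge e$.

By the Leibniz rule and minimality, $\partial^\alpha:N\to F/N'$ is $R$-linear. It is nonzero of degree $-|\alpha|$. Multiply it by the $(d+|\alpha|)$-th power of a general linear form. The resulting map of sheaves is nonzero because $N'$ is saturated.

For (4.2), take $F=R$ and $e=0$. ∎

**Corollary 4.2.** *Suppose $V'\not\subseteq N_{a+1}$. Let $b=a+j$ be the largest index with $V'\not\subseteq N_b$. There is a nonzero map*
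$$\psi:\widetilde{N_a}\to(N_{b+1}/N_b)^\sim(-j-1)$$
*with values in the image of $V'\otimes R$. For $\ell\in R_1$ we have $\ell\psi\in\mathcal H_j$, and $\ell\psi\ne0$ for general $\ell$.*

*Proof.* By (3.1), Lemma 4.1 applies with $N=N_a$, $N'=N_b$ and $e=j+1$. The values lie in $N_{b+1}/N_b$ because $V'\subseteq N_{b+1}$. ∎

In rank one this already gives Hartshorne's theorem [Ha], in the form we need.

**Corollary 4.3.** *Two nonzero ideal sheaves on $\mathbb P^r$ with the same Hilbert polynomial are equivalent in the Hilbert scheme. If they have $c_1=0$, they are equivalent to an ideal containing $x_0$.*

*Proof.* By Lemma 3.1 it suffices to consider terminal ideals. For such an ideal, (4.1) forces $\mathcal H_j=0$ for all $j$. Corollary 4.2 then gives $N_{a+1}=R$, so the ideal is $x_0^a\cdot(x_0,N_a)$. Its Hilbert polynomial determines $a=-c_1$ and the Hilbert polynomial of the nonzero ideal $N_a$ on $H$. Conclude by induction on $r$, the case $r=0$ being trivial. ∎

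## 5. Terminal stable sheaves of rank two

In rank two, $E_\phi$ may be isomorphic to $E$ even when $\phi\ne0$. The next lemma controls this.

**Lemma 5.1.** *Let $E$ be simple, and let $\phi\in\mathcal H_j$ satisfy $E_\phi\cong E$. Then $\phi$ is induced by an $R$-linear endomorphism $\vartheta$ of $F$ of degree $-j$. Moreover $\vartheta N_i\subseteq N_{i+j}$ for all $i>a$.*

*Proof.* An isomorphism $E\to E_\phi$ gives an automorphism $\theta=\sum_sx_0^s\vartheta_s$ of $F[x_0^{\pm1}]$, where $\vartheta_s\in\operatorname{End}_R(F)$ has degree $-s$. It carries $\Gamma$ to $\Gamma_\phi$ in large degrees.

The term of lowest weight of any element of $\Gamma_\phi$ lies in $\Gamma$. So the lowest nonzero term of $\theta$ is an endomorphism of $E$, hence a scalar. After rescaling,
$$\theta=1+\sum_{s>0}x_0^s\vartheta_s.$$

Put $\vartheta=\vartheta_j$. Applying $\theta$ to $x_0^aN_a$ shows that $\vartheta$ induces $\phi$. Applying it to $x_0^iN_i$ with $i>a$ gives $\vartheta N_i\subseteq N_{i+j}$ in large degrees. By saturation this holds in all degrees. ∎

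**Proposition 5.2.** *Let $r\ge2$. Let $E$ be a stable $A$-equivariant sheaf of rank two on $\mathbb P^r$ with $c_1\in\{0,-1\}$. Assume one of the following:*

*(i) $E_\phi\cong E$ for all $j$ and all $\phi\in\mathcal H_j$;*

*(ii) $E^{**}\cong\mathcal O^2$, and $E_\phi\cong E$ for all $j$ and all small $\phi\in\mathcal H_j$.*

*Then $E$ embeds in $\mathcal O^2$ in such a way that $x_0\mathcal O(-1)^2\subseteq E\subseteq\mathcal O^2$.*

*Proof.* Choose a homogeneous basis $u_1,u_2$ of $V$. We may multiply $V$ by a power of $x_0$ if we also twist the equivariant structure by a character. So we may assume $\deg u_2=0$ and $\deg u_1=\delta\ge0$. Define ideals of $R$ by
$$I_i=\{f: fu_2\in N_i\},\qquad J_i=\{f_1: f_1u_1+f_2u_2\in N_i\text{ for some }f_2\}.$$
The $I_i$ are saturated. Let $q$ be the largest index with $I_q\ne R$.

Call $\phi\in\mathcal H_j$ *admissible* if the hypothesis applies to it. We first check that
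$$\text{every }\phi\in\mathcal H_j\text{ with }a+j\ge q\text{ is admissible.}\tag{5.1}$$
Only case (ii) needs proof. There $H^0(E)=0$ by stability, so $q\ge0$. The space $H^0(E^{**})$ has a basis of two weight vectors $x_0^wf$ with $f\in F$, and each has $w=-\deg f\le0$. So the two elements $f$ are themselves sections of twists of $E^{**}$, and they are independent over $R$. The support of $E^{**}/E$ is a proper closed subset of $H$, so a nonzero element of $R$ multiplies both into $N_0$. Thus $N_i$ has rank two for all $i\ge0$, and (5.1) follows.

*Step 1: normalization.* Replace $E$ by a twist $E(s)$ and $V$ by $x_0^sV$. This only shifts the indices of the $N_i$, and we arrange that $a=-\delta$.

Let $L\subset E$ be the subsheaf defined by $\bigoplus x_0^iI_iu_2$. Then $E/L$ is defined by $\bigoplus x_0^iJ_iu_1\subseteq S\cdot x_0^au_1$, so $E/L\subseteq\mathcal O$. Stability gives
$$P_L<P_{E/L}\le P_{\mathcal O}.\tag{5.2}$$
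Hence $u_2\notin\Gamma$. Also, $I_i\ne0$ implies $c_1(L)\ge-i$. Therefore
$$q\ge0,\qquad I_i=0\ \text{ for }i<0.\tag{5.3}$$

Suppose that $V'\subseteq N_{a+1}$. If $\dim V'=1$, then every $N_i$ contains $V'\otimes R$ or is contained in it. A graded complement of $V'$ then splits $E$, contradicting stability. So $V'=V$ and $N_{a+1}=F$. By (5.3) we get $a=\delta=0$. Thus $x_0\mathcal O(-1)^2\subsetneq E\subseteq\mathcal O^2$. Such a sheaf has $c_1\in\{0,-1\}$, so the twist was trivial and we are done.

From now on suppose that $V'\not\subseteq N_{a+1}$. We derive a contradiction. Take $b=a+j$ and $\psi$ from Corollary 4.2.

*Step 2: $j=\delta$ and $b=0$.* If $V'=V$, then $b\ge q$. If $\dim V'=1$, then $\psi$ has torsion image, because $0\ne N_a\subseteq(V'\otimes R)\cap N_b$. In both cases all the maps $\ell\psi$ are admissible, so Lemma 5.1 applies to them.

An endomorphism of $F$ of degree $-j<0$ has the form
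$$f_1u_1+f_2u_2\mapsto hf_1u_2,\qquad\deg h=\delta-j.$$
Since some $\ell\psi$ is nonzero, we get $j\le\delta$, that is, $b\le0$. We also get $J_a\ne0$.

If $V'=V$, then $b\ge q\ge0$. If $\dim V'=1$, the image of a nonzero $\ell\psi$ is a torsion subsheaf of a twist of $(R/I_b)^\sim$. So $I_b\ne0$, and $b\ge0$ by (5.3). In both cases $b=0$ and $j=\delta$.

Let $\nu\in\mathcal H_\delta$ be the map induced by $f_1u_1+f_2u_2\mapsto f_1u_2$. It is a nonzero multiple of any nonzero $\ell\psi$. Lemma 5.1 now gives three facts:

(a) the admissible elements of $\mathcal H_\delta$ are scalar multiples of $\nu$;

(b) the admissible elements of $\mathcal H_{j'}$ are zero for $j'>\delta$;

(c) $J_i\subseteq I_{i+\delta}$ for $i>a$.

*Step 3: $q=0$.* Suppose $q\ge1$. By (3.1) and (c),
$$\partial^\alpha J_a\subseteq J_{a+q}\subseteq I_q\quad\text{for }|\alpha|\le q.$$
Lemma 4.1 gives a nonzero map $\widetilde{J_a}\to(R/I_q)^\sim(-q)$. Twist it by $-\delta$, and compose with the surjection $\widetilde{N_a}\to\widetilde{J_a}(-\delta)$ and the inclusion $(R/I_q)u_2\subseteq N_{q+1}/N_q$. We obtain a nonzero element of $\mathcal H_{\delta+q}$. It is admissible by (5.1), contradicting (b).

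So $q=0$. Hence $L$ is the ideal sheaf in $\mathbb P^r$ of the nonempty subscheme $W\subseteq H$ defined by $I_0$. By (5.1) and (a),
$$\operatorname{Hom}\big(\widetilde{N_a},\mathcal O_W(-\delta)\big)=k\nu.\tag{5.4}$$

*Step 4: $W$ is a reduced point.* The linear map $\ell\mapsto\ell\psi$ has image $k\nu$. Its kernel is a hyperplane of $R_1$, which generates the ideal of a point $z\in H$. This ideal annihilates the image of $\nu$, so $\mathcal O_W$ contains a copy of $k(z)$.

By (5.4), $\dim\operatorname{Hom}(\widetilde{N_a},k(z))\le1$. So the torsion-free sheaf $\widetilde{N_a}$ on $H$ has rank one and is invertible at $z$. Consequently
$$\widetilde{N_a}(\delta)\cong\widetilde{J_a}\cong\mathcal I_Z(-d),\qquad d\ge0,\quad z\notin Z.$$
By (5.4) again, the image of every map $\widetilde{J_a}\to\mathcal O_W$ is annihilated by the ideal of $z$.

A form of degree $d$ not vanishing at $z$ gives a map $\mathcal I_Z(-d)\to\mathcal O_W$ that is surjective at $z$. Hence $W=\{z\}\sqcup W'$, with $z$ reduced. If $W'$ were nonempty, (4.2) would give a nonzero map $\widetilde{J_a}\to\mathcal O_{W'}\subset\mathcal O_W$, whose image is not supported at $z$. So $W=\{z\}$.

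*Step 5.* Now $P_L=P_{\mathcal O}-1$, so (5.2) forces $E/L=\mathcal O$. Since $\operatorname{Ext}^1(\mathcal O,L)=H^1(\mathcal I_z)=0$, the sheaf $E$ splits. This contradicts stability. ∎

## 6. Subsheaves of the trivial bundle

In this section $c_1=0$ and $p=2P_{\mathcal O}-P$ is nonzero. Its degree $m$ satisfies $m\le n-2$. For a linear subspace $\Lambda\subseteq\mathbb P^n$, let $Y_\Lambda\subseteq M(P)$ be the set of points $[E(K)]$ with $K\subseteq\mathcal O^2_\Lambda$.

**Lemma 6.1.** *$Y_\Lambda$ is closed.*

*Proof.* It is the image of an open subset of a Quot scheme. By Langton's theorem, a point of its closure is represented by the semistable special fibre $E_0$ of a flat family $\mathcal E$ over a discrete valuation ring $D$, whose generic fibre has the form $E(K)$.

The $D$-module $\operatorname{Hom}(\mathcal E,\mathcal O)$ is free of rank two, and its reduction injects into $\operatorname{Hom}(E_0,\mathcal O)$. A basis gives a map $\mathcal E\to\mathcal O^2$ whose two components remain linearly independent on $E_0$.

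If $E_0\to\mathcal O^2$ were not injective, its image would have rank one, and $c_1\ge0$ by semistability. The image would then lie in some $v\mathcal O$, contradicting linear independence. So this map is injective, and $\mathcal O^2/\mathcal E$ is flat over $D$. The ideal of $\Lambda$ annihilates the generic fibre of $\mathcal O^2/\mathcal E$, hence all of it. Thus $[E_0]\in Y_\Lambda$. ∎

**Proposition 6.2.** *Let $\Lambda=\mathbb P^r$ with $r\ge m+1$, and let $y\in Y_\Lambda$ be terminal.*

1. *If $r\ge m+2$, then $y$ is equivalent to a point of $Y_H$.*
2. *If $r=m+1$, then either $y$ is extremal of type I, or $y=[E(K)]$ for some $K\subseteq \mathcal O_\Lambda^2$ with $\operatorname{Hom}(K,\mathcal O_\Lambda(-1))\ne0$.*

*Proof.* Write $y=[E(K)]$. The sheaf $K$ has rank two on $\Lambda$. We have $c_1(K)=0$ in case (1) and $c_1(K)<0$ in case (2).

If $y$ is strictly semistable, take $K=\mathcal J\oplus\mathcal J'$ as in Lemma 2.1(2). Then (1) follows by applying Corollary 4.3 to each summand. Statement (2) follows from $c_1(\mathcal J)<0$.

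Now let $y$ be stable. By Lemmas 3.1 and 3.2, $A$ acts on $k^2=H^0(E(K)^{**})$, and $K\subseteq k^2\otimes\mathcal O_\Lambda$ is invariant. Apply the construction of §4 to $K$. By (4.1), terminality and Lemma 2.1(3),
$$\text{if }K_\phi\subseteq\mathcal O_\Lambda^2,\text{ then }K_\phi=gK\text{ for some }g\in\mathrm{GL}_2(k).\tag{6.1}$$

(1) Here $K^{**}=\mathcal O_\Lambda^2$, and $K$ is stable by Lemma 2.1. By (6.1), hypothesis (ii) of Proposition 5.2 holds for $K$. So $x_0$ annihilates $K^{**}/K$, and $y\in Y_H$.

(2) Since $c_1(K)<0$, Lemma 2.1 shows that
$$K\text{ has no rank one subsheaf with }c_1=0.\tag{6.2}$$
Twist the action by a character so that $k^2$ has a basis $v_1,v_2$ of weights $0$ and $w\ge0$. Let $N$ be the weight zero part of $\bigoplus_dH^0(K(d))\subseteq S^2$.

If $N=0$, the $v_1$-coordinate of every section of $K$ is divisible by $x_0$. This gives a nonzero map $K\to\mathcal O(-1)$.

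Suppose $N\ne0$. The support of $\mathcal O_\Lambda^2/K$ is a proper invariant closed subset, so it lies in $H$. If $N\subseteq vR$ for some $v\in k^2$, then $K$ contains both $x_0^ev$ for large $e$ and $fv$ for some $0\ne f\in R$. This contradicts (6.2). So $N$ lies in no $vR$, and in particular $w=0$.

It follows that $\tau_c$ and $\tau_{tc}=\lambda_t\tau_c\lambda_t^{-1}$ act in the same way on $k^2$ for all $t\ne 0$. Letting $t\to0$ shows that $A$ acts trivially on $k^2$. In the notation of §3 we therefore have $V'=V=k^2$, $a=0$ and $N_0=N$.

Every $K_\phi$ now lies in $\mathcal O_\Lambda^2$. By (6.1) it is $\lambda$-invariant, since $g$ commutes with $\lambda$. By (4.1) this forces $\phi=0$. Corollary 4.2 gives $N_1=F$, so $\mathcal O_\Lambda^2/K=\mathcal O_H^2/\widetilde N$.

This quotient has dimension $m=\dim H$, so $N$ has rank one. Hence $\widetilde N=\mathcal I_Z(-d)$, embedded by forms $(f_1,f_2)$. They are linearly independent because $N$ lies in no $vR$. In particular $m\geq1$ and $d\geq1$. So $y$ is extremal of type I. ∎

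**Proposition 6.3.** *Let $\dim\Lambda=m+1$ and $[E(K)]\in Y_\Lambda$. If $\operatorname{Hom}(K,\mathcal O_\Lambda(-1))\ne0$, then $[E(K)]$ is equivalent to an extremal sheaf of type II.*

*Proof. Step 1: splitting $K$.* Let $\eta:K\to\mathcal O(-1)$ be nonzero, with kernel $K'\cong\mathcal I_{Z'}(-d')$ and image $K''\cong\mathcal I_{Z''}(-d'')$. Clearly $d''\ge1$. Also $d'\ge1$ by (6.2), which uses only semistability. We claim that $K'\oplus K''$ has a semistable embedding giving a point equivalent to $[E(K)]$.

Consider the flat family
$$K_t=\{(u,u'')\in K\oplus K'':\eta(u)=tu''\}.$$
It has $K_0=K'\oplus K''$, and $K_t\cong K$ for $t\ne0$. Let $h$ be one of the two pairs $(x_0^{d''},x_1^{d''})$ and $(x_1^{d''},x_0^{d''})$, chosen so that it is not generically proportional to $K'\subset\mathcal O^2$. Define
$$\Phi_t:K_t\to\mathcal O^2,\qquad (u,u'')\mapsto u+u''h.$$
Then $\Phi_0$ is injective.

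We check that $\Phi_0$ is semistable. For every $\xi\neq0$, the sheaf $\xi\Phi_0(K_0)$ contains a copy of $K''$.

- If $\xi(K')\ne0$, it also contains a copy of $K'$. Its Hilbert polynomial is then at least $\max(P_{K'},P_{K''})\ge P_K/2$.
- If $\xi(K')=0$, then $\xi(K)$ is a quotient of $K''$. Hence $P_{K''}\ge P_{\xi(K)}\ge P_K/2$.

So $\Phi_t$ is a semistable embedding for $t$ in a neighbourhood of $0$. Together with (2.1), this proves the claim.

*Step 2.* Apply Step 1 again, to the map
$$(x_0^{d'-1},x_1^{d''-1}):K'\oplus K''\to\mathcal O(-1),$$
whose image has $c_1=-1$. We may therefore assume that
$$K=\mathcal I_{Z_1}(-1)\oplus\mathcal I_{Z_2}(-d)\ \subseteq\ G=\mathcal O(-1)\oplus\mathcal O(-d),\qquad d\ge1.$$

*Step 3: removing $Z_1$.* Suppose $Z_1\ne\emptyset$, so that $\dim\Lambda\ge2$. Embed $G$ in $\mathcal O^2$ by
$$\begin{pmatrix}x_0&x_1^d\\x_1&x_2^d\end{pmatrix}.$$
For $\xi=(\alpha,\beta)\ne0$, the forms $\alpha x_0+\beta x_1$ and $\alpha x_1^d+\beta x_2^d$ are coprime. So if a subsheaf of $G$ agrees with $G$ outside codimension two, its image under each $\xi$ has $c_1=0$. By Lemma 2.1, every such subsheaf is semistably embedded. By (2.1) we may use this embedding for $K$.

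By (4.2) there is a nonzero map $\sigma:\mathcal I_{Z_2}(-d)\to\mathcal O_{Z_1}(-1)$. Write its image as $C=(\mathcal I_{Z_1'}/\mathcal I_{Z_1})(-1)$, where $Z_1'\subsetneq Z_1$. Then
$$\frac{\mathcal I_{Z_1'}(-1)\oplus\mathcal I_{Z_2}(-d)}{\mathcal I_{Z_1}(-1)\oplus\ker\sigma}\cong C\otimes k^2 .$$
The preimages of $C\otimes l$, for lines $l\subset k^2$, form a flat family of subsheaves of $G$ over $\mathbb P^1$. All of them agree with $G$ outside codimension two. The family joins $K$ to $\mathcal I_{Z_1'}(-1)\oplus\ker\sigma$, which has the same form as $K$ with a strictly smaller $Z_1$. By Noetherian induction we reach $Z_1=\emptyset$, which is type II. ∎

## 7. Proof of Theorems A and B

Twist so that $c_1\in\{0,-1\}$.

**Every point of $M(P)$ is equivalent to an extremal sheaf.** Apply Lemma 3.1 with $r=n$ and $Y=M(P)$. We may then assume that the point $[E]$ is terminal.

If $E$ is strictly semistable, then $c_1=0$, and $E$ is S-equivalent to some $\mathcal I_Z\oplus\mathcal I_{Z'}\subseteq\mathcal O^2$.

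If $E$ is stable, it is $A$-equivariant by Lemma 3.2. By (4.1) and terminality, $E_\phi\cong E$ for all $\phi$. Proposition 5.2(i) gives $E=E(K)$ with $K\subseteq\mathcal O_H^2$.

Suppose $c_1=-1$. Then $K$ has rank one on $H$, so $K=\mathcal I_Z(-d)$, embedded by forms $(f_1,f_2)$. If these were linearly dependent, some $E\cap v\mathcal O$ would have $c_1=0$, contradicting stability. So $E$ is extremal of type I.

Suppose $c_1=0$. We have shown that the point is represented by a subsheaf of $\mathcal O^2$. If $p=0$, this subsheaf is $\mathcal O^2$. Otherwise the point lies in $Y_{\mathbb P^n}$. By Lemma 6.1, we may apply Lemma 3.1 to each $Y_\Lambda$. Alternating it with Proposition 6.2(1), we reach a terminal point of $Y_\Lambda$ with $\dim\Lambda=m+1$. Propositions 6.2(2) and 6.3 join this point to an extremal sheaf.

**Extremal sheaves with the same Hilbert polynomial are equivalent.** In type I, the polynomial $p$ has degree $s$ and multiplicity $1$. In type II, it has degree $s-1$ and multiplicity $d+1\ge2$. So $P$ determines the type and $s$. It then determines $P_K$, and hence $d$ and the Hilbert polynomial of $Z$.

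The group $\mathrm{GL}_{n+1}$ is open in an affine space, so we may move the two sheaves until they have the same $\Lambda$. By (2.1) we may use the embedding $(x_0^d,x_1^d)$ in type I, and the matrix of §2 in type II. These embeddings are semistable for every $Z$. Each therefore defines a morphism from the Hilbert scheme of the subschemes $Z\subset\Lambda$ to $M(P)$. Corollary 4.3 now shows that the two sheaves are equivalent. This proves Theorem A.

Finally, we have shown that $M(P)$ is nonempty exactly when $P$ is the Hilbert polynomial of an extremal sheaf. Up to isomorphism, the sheaves $\mathcal I_Z(-d)$ with $d\ge1$ are exactly the sheaves $\mathcal J(-1)$ with $\mathcal J$ a nonzero ideal sheaf. Computing $p=2P_{\mathcal O_\Lambda}-P_K$ in types I and II gives the two formulas of Theorem B. ∎
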